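\documentclass[11pt]{amsart}
\usepackage{amssymb}
\title{On elementary equivalence, isomorphism and finite sets in function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{ques}{Question}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\End}{\operatorname{End}}
\begin{document}

\begin{abstract}
We prove that elementarily equivalent function fields over an algebraically
closed field are isomorphic, in every dimension and characteristic. We also
prove that every finitely generated field is singled out among finitely
generated fields by one sentence; in characteristic two this was known in high
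dimension only under resolution of singularities. Both results come from a
definability theorem: the finite subsets of a function field are the instances
of a single formula. We establish this over every base field of positive
characteristic and, apart from two classes of curves, over every large field of
characteristic zero.
\end{abstract}
\maketitle

\noindent
Notation: Formulas are in the language of rings, and ``definable'' allows
parameters. A family of sets is \emph{uniformly definable} if its members are
the instances of one formula, with the parameter ranging over a definable set.
The group of $n$th powers in $K^\times$ is written $K^{\times n}$.

\section{Introduction}

\subsection{The elementary equivalence versus isomorphism problem}
As in \cite{Clark}, we call $K$ a \textbf{function field with respect to $k$}
if $k$ embeds in $K$ as a relatively algebraically closed subfield over which
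$K$ is finitely generated. We write $K/k$ once such a \textbf{$k$-structure}
has been chosen. The transcendence degree, always assumed positive, is called
the \textbf{dimension}. The following is Question 1 of \cite{Clark}.

\begin{ques}
If two function fields with respect to $k$ have the same first-order theory,
must they be isomorphic as fields?
\end{ques}

\noindent
The problem was posed by Pop \cite{Pop02} in two settings: the geometric one,
where $k$ is algebraically closed, and the arithmetic one, where $k$ is a finite
field or a number field. In the geometric setting the known results are these
(see \cite[Theorems 1 and 2]{Clark}).

\begin{thm}[\cite{Duret}, \cite{Pierce}, \cite{Pop02}]\label{old-geom}
Let $K_1\equiv K_2$ be function fields with respect to an algebraically closed
field $k$. They have the same dimension, and: \\
a) If $K_1$ is of general type, or is one-dimensional of genus other than one,
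then $K_1\cong K_2$. \\
b) If $K_1$ has genus one, so does $K_2$, and for suitable $k$-structures there
are two isogenies of coprime degrees between the corresponding elliptic curves.
\end{thm}

\noindent
In the arithmetic setting Pop showed that elementarily equivalent fields embed
in one another. Clark called such fields isogenous, and by studying isogeny he
answered Question 1 for pairs of Severi-Brauer varieties or quadric surfaces
over fields algebraic over the prime field, and for conics and certain genus one
curves over number fields \cite[Theorems 7 and 10, Corollaries 8 and 9]{Clark}.
Work of Rumely \cite{Rumely}, Scanlon \cite{Scanlon} and Pop \cite{Pop17} later
led to the following theorem of Dittmann and Pop.

\begin{thm}[\cite{DP}]\label{old-arith}
Let $K$ be a finitely generated field. If $K$ has characteristic two and
transcendence degree at least four, assume resolution of singularities over
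$\F_2$. Then there is a sentence whose finitely generated models are exactly
the fields isomorphic to $K$.
\end{thm}

\noindent
Its proof defines the prime divisors of $K$ by means of higher cohomological
local-global principles, and this is where resolution is used. The case of
function fields over $\C$ is raised as a further problem in \cite[\S1.1]{DP}.

\subsection{Defining finite sets}
We use neither isogeny nor definable valuations. Our tool is the following
property.

\medskip\noindent
Definition: A field $K$ \textbf{defines finite sets} if the family of all finite
subsets of $K$ is uniformly definable.

\medskip\noindent
In such a field one can say ``$K$ is generated by $x_1,\ldots,x_n$'', which is
the statement that Question 1 calls for. That finite sequences should be coded
first is the plan of \cite{Rumely}, \cite{Scanlon} and \cite{DP}; for polynomial
rings see \cite{Bauval}. What is new is the code. We apply G\"odel's Chinese
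remainder trick in the group $K^\times$, with the subgroups $K^{\times n}$ as
moduli. An element $w$ is far from determined by its class modulo $n$th powers.
But for large $n$ it is determined by the classes of three of its translates, by
the $abc$ theorem for function fields. So it is enough to define $n$th powers
uniformly in $n$.

\subsection{Statement of results}
A field $k$ is \textbf{large} if every smooth $k$-curve with a rational point
has infinitely many. Algebraically closed, real closed, PAC and henselian fields
are large.

\begin{thm}\label{main}
Let $K_1\equiv K_2$ be function fields with respect to $k$. Then
$K_1\cong K_2$ in each of the following cases: \\
a) $k$ is algebraically closed. \\
b) $k$ is algebraic over $\F_p$. \\
c) $k$ is a large algebraic extension of $\Q$ and, in case $k$ is real closed,
$K_1$ is formally real or has dimension at least two.
\end{thm}

\begin{thm}\label{single}
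a) For every finitely generated field $K$ there is a sentence whose finitely
generated models are exactly the fields isomorphic to $K$. \\
b) Let $K/k$ be a function field, with $k$ algebraically closed. Suppose the
characteristic is positive or the dimension is at least two. Then one sentence
characterizes $K$ up to isomorphism among function fields with respect to $k$,
and one sentence with constants from $k$ characterizes $K/k$ up to
$k$-isomorphism among function fields over $k$.
\end{thm}

\noindent
Theorems \ref{main}a) and \ref{single}a) settle Pop's problem in both of its
settings. The results rest on the next theorem.

\begin{thm}\label{finite}
A function field $K/k$ of dimension $d$ defines finite sets in each of the
following cases: \\
a) $k$ is any field of positive characteristic. \\
b) $d\geq2$, and $k$ is a large field or a number field. \\
c) $d=1$, and $k$ is a large field which is neither algebraically closed nor
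real closed; or $d=1$, $k$ is real closed and $K$ is formally real.
\end{thm}

\noindent
Remarks: \\
$\bullet$ The new case of Theorem \ref{single}a) is characteristic two. Our
proof treats all positive characteristics at once and needs nothing deeper than
the Riemann-Hurwitz formula. In characteristic zero we quote Theorem
\ref{old-arith}.

\smallskip\noindent
$\bullet$ For curves in characteristic zero, Theorem \ref{main}a) is a short
consequence of Theorem \ref{old-geom}. For curves in positive characteristic,
Theorem \ref{single}b) includes the genus one case left open in \cite{Duret} and
\cite{Pierce}.

\smallskip\noindent
$\bullet$ The proofs show, for example, that $\C[t_1,t_2]$ is definable in
$\C(t_1,t_2)$, and that $k[t]$ is definable in $k(t)$ for every algebraically
closed $k$ of positive characteristic. For $k=\overline{\F}_p$ an existential
definition was recently given by Fehm \cite{Fehm}. For most of the fields in
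Theorem \ref{finite}c), valuation rings and holomorphy rings are definable by
\cite{BDD}.

\smallskip\noindent
$\bullet$ Some hypothesis on $k$ is needed: Question 1 has a negative answer
over a suitable real closed field. This example, and the cases we cannot treat,
are in Section \ref{last}.

\section{Coding finite sets by powers}

\subsection{Preliminaries on curves}\label{curves}
Let $K/k$ be a function field with transcendence basis $t_1,\ldots,t_d$. Inside
an algebraic closure of $K$, let $F_i$ be the algebraic closure of
$k(t_j:j\neq i)$, and put $M_i=KF_i$. Then $M_i$ is the function field of a
smooth projective curve over the algebraically closed field $F_i$. The
intersection of the $F_i$ is algebraic over $k$, so every element of
$K\setminus k$ is nonconstant on one of these $d$ curves.

We fix a one-variable function field $M/F$, with $F\supset k$ algebraically
closed and $M\supset K$, and an element $\theta\in K$ with $d\theta\neq0$ in
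$M/F$. In characteristic zero take $M=M_1$. In characteristic $p$ take
$M=M_1^{p^e}$, where $e$ is maximal such that this field contains $K$.
Restricting a pole of $\theta$ to $K$ and normalizing, we get a valuation $v$ of
$K$, trivial on $k$, with value group $\Z$. We also fix $t\in K$ with $v(t)=1$.

On a curve of genus $g$, a function $f$ of degree $h$ with $df\neq0$ satisfies
the Riemann-Hurwitz inequality
\begin{equation}\label{RH}
\sum_P(e_P-1)\leq 2h+2g-2,
\end{equation}
where the $e_P$ are its ramification indices. The next lemma is an application
of the Mason-Stothers $abc$ argument.

\begin{lemma}\label{rigid}
Let $w_0\in M$ be such that neither $w_0$ nor $w_0/\theta$ lies in $F$. For all
sufficiently large $n$, the only $w\in M$ satisfying
\[
\frac{w-a}{w_0-a}\in M^{\times n}\qquad\text{for }a=0,\,1,\,\theta
\]
is $w=w_0$.
\end{lemma}

\noindent
Proof: If $dw\neq0$, put $(f,f_0)=(w,w_0)$. Otherwise put
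$(f,f_0)=(w/\theta,w_0/\theta)$. In both cases $df\neq0$, the function $f_0$ is
nonconstant, and $f/f_0$ and $(f-1)/(f_0-1)$ are $n$th powers. Note that there
are only two possibilities for $f_0$.

Let $h=\deg f$, let $g$ be the genus of $M$, and let
$S=f_0^{-1}\{0,1,\infty\}$. By \eqref{RH}, the set $f^{-1}\{0,1,\infty\}$ has at
least $h+2-2g$ points. At those outside $S$ the ramification index of $f$ is a
multiple of $n$. Hence
\[
h+2-2g\leq \#S+3h/n,
\]
and for $n\geq6$ we get $h\leq2\#S+4g$. The degrees of $f/f_0$ and
$(f-1)/(f_0-1)$ are therefore bounded independently of $n$ and $w$. A
nonconstant $n$th power has degree at least $n$, so for large $n$ we have
$f=cf_0$ and $f-1=c'(f_0-1)$ with $c,c'\in F$. Since $f_0\notin F$, this forces
$c=c'=1$. \qed

\subsection{A G\"odel function}
Definition: $K/k$ \textbf{has definable powers} if there is a subgroup
$H\subset k^\times$ such that the groups
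\[
P_s=H\cdot K^{\times N_s}\qquad(s\geq1)
\]
form a uniformly definable family, where either $N_s=s$ for all $s$, or
$N_s=(r^s-1)/(r-1)$ for a fixed integer $r\geq2$.

\medskip\noindent
In both cases $N_1=1$, the sequence $N_s$ is increasing, and
$\gcd(N_s,N_{s'})=N_{\gcd(s,s')}$. Since $v(P_s)=N_s\Z$, we have
$P_S\subset P_s$ if and only if $s\mid S$.

\begin{prop}\label{code}
If $K/k$ has definable powers, then $K$ defines finite sets.
\end{prop}

\noindent
Proof: For $A=(A_0,A_1,A_\theta)\in K^3$, put
\[
D_s(A)=\{w\in K: w-a\in A_aP_s\text{ for }a=0,1,\theta\}.
\]
For $u\in K$ and $S\geq1$, put
\[
W(A,u,S)=\{w\in K: D_s(A)=\{w+u\}\text{ for some }s\text{ with }
P_S\subset P_s\}.
\]
These sets form a uniformly definable family. Each is finite, because $S$ has
finitely many divisors. We must show that every finite set occurs. The empty set
is $W((1,1,1),0,1)$.

Let $w_1,\ldots,w_m\in K$ be distinct, with $m\geq1$. For each $i$ there is at
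most one $h\geq2$ with $w_i+\theta^h\in F$, and at most one with
$(w_i+\theta^h)/\theta\in F$. So we can choose $u=\theta^h$ such that every
$w_i'=w_i+u$ satisfies the hypothesis of Lemma \ref{rigid}. Choose distinct
primes $s_1,\ldots,s_m$ so large that the lemma applies to $w'_i$ with
$n=n_i:=N_{s_i}$. The $n_i$ are pairwise coprime, so there are integers $e_i$
with $e_i\equiv1\pmod{n_i}$ and $e_i\equiv0\pmod{n_j}$ for $j\neq i$. Set
\[
A_a=\prod_{i=1}^m(w_i'-a)^{e_i}\quad(a=0,1,\theta),\qquad S=s_1\cdots s_m.
\]
Then $A_aP_{s_i}=(w_i'-a)P_{s_i}$. As $F$ is algebraically closed,
$P_{s_i}\subset M^{\times n_i}$, so Lemma \ref{rigid} gives
$D_{s_i}(A)=\{w_i'\}$. Any divisor $s>1$ of $S$ is divisible by some $s_i$, and
then $D_s(A)\subset\{w_i'\}$. Finally $D_1(A)=K\setminus\{0,1,\theta\}$ is not a
singleton. Therefore $W(A,u,S)=\{w_1,\ldots,w_m\}$. \qed

\medskip\noindent
A finite extension $K'$ of $K$ is interpretable in $K$, with $K$ as a definable
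subset. So if $K'$ defines finite sets, then so does $K$. In proving Theorem
\ref{finite} we may thus make a finite extension of the constant field. This
does not change the curves $M_i/F_i$.

\section{Positive characteristic}

\noindent
In this section $k$ is any field of characteristic $p>0$. Let $g$ bound the
genera of the curves $M_i/F_i$, and choose $r=p^e$ with
\begin{equation}\label{r}
r-6-\sqrt r>4g.
\end{equation}
After extending constants, we may assume that $\F_r\subset k$.

\subsection{Frobenius orbits}
The definability of Frobenius orbits goes back to Pheidas \cite{Pheidas}. For
general function fields it is due to Eisentr\"ager and Shlapentokh \cite{ES},
Pasten \cite{Pasten} and Daans \cite[\S4]{Daans}. We prove the variant that we
need. Let $\Fr(x,y)$ be the symmetric relation
\[
\bigwedge_{c\in\F_r}\exists z\neq0\quad y-c=(x-c)z^{r-1}.
\]

\begin{lemma}\label{frob}
a) $\Fr(x,x^{r^s})$ holds for all $x\in K$ and $s\geq0$. \\
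b) If $\Fr(x,y)$ holds and $x\notin k$, then $y=x^{r^m}$ for some $m\in\Z$.
\end{lemma}

\noindent
Proof: Part a) follows from $x^{r^s}-c=(x-c)^{r^s}$. For b), work on a curve
$M_i/F_i$ on which $x$ is nonconstant. Write $x=x_0^{p^a}$ with $x_0\in M_i$ and
$dx_0\neq0$, and put $h=\deg x_0$. Let $T$ be the set of points at which $x_0$
is unramified and takes a value in $\F_r$. Since $e_P\leq2(e_P-1)$ at a ramified
point, \eqref{RH} gives
\[
\#T\geq(r-4)h-4g+4>0.
\]
Let $P\in T$ and $c=x(P)\in\F_r$. Then $x-c$ has order $p^a$ at $P$, which is
not divisible by $r-1$. So $P$ is a zero or a pole of $y-c$. In particular $y$
is nonconstant, and we write $y=y_0^{p^b}$ with $dy_0\neq0$. By symmetry we may
assume that $\deg y_0\leq h$.

Then $y$ has at most $h$ distinct poles, so $x(P)=y(P)\in\F_r$ at no fewer than
$(r-5)h-4g+4$ points. Choose $j\equiv a-b\pmod e$ with $|j|\leq e/2$. All these
points are zeros of the function
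\[
y_0-x_0^{p^j}\quad(\text{if }j\geq0),\qquad
y_0^{p^{-j}}-x_0\quad(\text{if }j<0).
\]
Its degree is at most $(1+\sqrt r)h$, so by \eqref{r} it vanishes identically.
As $dx_0$ and $dy_0$ are nonzero, $j=0$. Thus $x_0=y_0$ and $e\mid b-a$. \qed

\subsection{The proof of Theorem \ref{finite}a)}
Since $v(t)=1$, Lemma \ref{frob} shows that
\[
J=\{\tau\neq t:\Fr(t,\tau)\}=\{t^{r^s}:s\geq1\}.
\]
We use $\tau\in J$ to prescribe the exponent, by a device also found in
\cite{Daans} and \cite[Lemma 2.3]{Fehm}.

\medskip\noindent
Claim: Let $\tau=t^q\in J$ and $x\in K^\times$. Then $y=x^q$ if and only if
\[
\Fr(x,y)\ \wedge\ \Fr(xt,y\tau)\ \wedge\ \Fr(x(t+1),y(\tau+1)).
\]

\noindent
Proof: Necessity is Lemma \ref{frob}a). Assume the three conditions. If
$x\in k$, then $y\in k$, by Lemma \ref{frob}b) and symmetry. Also
$yt^q=(xt)^{q'}$ for some $q'\in r^{\Z}$. Applying $v$ gives $q'=q$, so $y=x^q$.

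If $x\notin k$, then $y=x^{q_1}$ with $q_1\in r^\Z$. In the vector space
$(K^\times/k^\times)\otimes\Q$ the class of $x$ is nonzero, and the classes of
$t$ and $t+1$ are independent. So $x$ is independent of some $z\in\{t,t+1\}$.
Then $xz\notin k$, and $x^{q_1}z^q=(xz)^{q_2}$ for some $q_2\in r^\Z$.
Independence gives $q_1=q_2=q$. \qed

\medskip\noindent
It follows that the groups
\[
\{w\in K^\times:w^{r-1}=x^{r^s}/x\text{ for some }x\in K^\times\}
=\F_r^\times\cdot K^{\times(r^s-1)/(r-1)}
\]
are uniformly definable, with parameter $t^{r^s}\in J$. So $K/k$ has definable
powers, and Proposition \ref{code} applies. \qed

\section{Characteristic zero}

\noindent
Throughout this section the characteristic is zero, and differentials are taken
over $k$. Only the elements of $k$ have differential zero. We will use the
following observation twice.
\begin{equation}\label{res}
\text{If $\tau\in K^\times$ and $d\tau/\tau=\lambda\,dt/t$ with $\lambda\in k$,
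then $\lambda=v(\tau)\in\Z$.}
\end{equation}
Indeed $\tau$ is algebraic over $k(t)$, so we can expand it as a Laurent series
in $t$ in the completion of $k(t,\tau)$ at $v$, and compare residues.

\subsection{Background on large fields}
A large field $k$ is existentially closed in $k((\eps))$, its finite extensions
are large, and a smooth irreducible $k$-variety with a rational point has a
Zariski-dense set of them \cite[\S1]{Pop96}. Moreover $k$ is definable in every
function field $K/k$ \cite[\S\S1--2]{PP}.

Let $k$ be large and contain the $\ell$th roots of unity, where $\ell$ is prime.
For $x,y\in K\setminus k$, $a,b\in k$ and $c,\eps\in k^\times$, consider the
symbol algebra of degree $\ell$
\[
B_c(x,y;a,b;\eps)=
\left(1+\frac{\eps}{x-a},\ 1+\frac{c\,\eps}{y-b}\right)_\ell .
\]
It is split if and only if it has zero divisors, which is a first-order
condition. The idea of solving equations over $k((\eps))$ and descending to $k$
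is used in a similar way in \cite{BDD}.

\begin{lemma}\label{split}
Suppose $y=f(x)$ with $f\in k(T)$ nonconstant, and $b\neq f(a)$ in $\PP^1(k)$.
For any $c\in k^\times$ there is $\eps\in k^\times$ such that
$B_1(x,y;a,b;\eps)$ and $B_c(x,y;a,b;\eps)$ are both split.
\end{lemma}

\noindent
Proof: First let $\eps$ be an indeterminate, and put $E=k((\eps))$. Consider the
algebra $(\alpha,\beta)_\ell$ over $E(T)$, where
\[
\alpha=1+\eps/(T-a),\qquad \beta=1+c\,\eps/(f(T)-b).
\]
Let $\xi$ be a closed point of $\PP^1_E$. Its residue field $E(\xi)$ is a
complete discretely valued field of residue characteristic zero. If $\xi$ does
not reduce to $a$, then $\alpha(\xi)$ is a principal unit of $E(\xi)$. If $\xi$
reduces to $a$, then $f(\xi)$ reduces to $f(a)\neq b$, and $\beta(\xi)$ is a
principal unit. Principal units are $\ell$th powers. Hence one of $\alpha,\beta$
is an $\ell$th power in the completion of $E(T)$ at $\xi$, and the algebra
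splits there.

By Faddeev's theorem \cite[\S6.4]{GS}, a class in $\Br(E(T))$ with no residues
comes from $\Br(E)$. Our class also splits in the completion at a rational
point, so it is zero. The same holds with $1$ in place of $c$.

Choose a pair of zero divisors in each of the two algebras, with coordinates in
$E[T]$. After clearing denominators, their existence amounts to a finite system
of polynomial equations and inequations over $k$, in $\eps$ and the coefficients
of these coordinates. We add the inequation $\eps\neq0$. The system has a
solution in $E$, hence one in $k$. Now substitute $x$ for $T$. \qed

\subsection{Algebraic dependence}
Quadratic forms detect algebraic dependence over base fields of finite
cohomological dimension, under mild conditions \cite{Pop02}, \cite{Poonen},
\cite{PP}. The following weaker statement needs no cohomological assumption.

\begin{lemma}\label{dep}
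Let $k$ be large or a number field. Then $k$ is definable in $K$, and there is a
definable relation $R$ on $K$ such that
\[
y\in k(x)\ \Longrightarrow\ R(x,y)\ \Longrightarrow\
y\text{ is algebraic over }k(x).
\]
\end{lemma}

\noindent
Proof: Over a number field, algebraic dependence over $k$ is itself definable
\cite[Theorem 1.4]{Poonen}. Let $k$ be large, and take $\ell=2$. For
$x,y\notin k$, call $(a,b)\in k^2$ \emph{obstructed} if $B_1(x,y;a,b;\eps)$ is
nonsplit for every $\eps\in k^\times$. Let $R(x,y)$ say that either $y\in k$, or
$x,y\notin k$ and for each $a\in k$ at most one pair $(a,b)$ is obstructed. The
first implication follows from Lemma \ref{split}.

For the second, suppose that $x$ and $y$ are algebraically independent. By
generic smoothness there is a variety $X$ with function field $K$ on which
$(x,y)$ is a smooth morphism to $\mathbb A^2$. Its image $U$ is open and dense.
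Let $(a,b)\in U(k)$, and let $P$ be a closed point above it. Then $x-a$ and
$y-b$ are part of a regular system of parameters at $P$. Along the prime divisor
$D=\{x=a\}$ through $P$, the first entry of $B_1$ has order $-1$ and the second
is a unit. The restriction of the second entry to $D$ has order $-1$ along
$y=b$, so it is not a square. Thus $B_1$ has a nontrivial residue at $D$, for
every $\eps\in k^\times$. So all points of $U(k)$ are obstructed. As $k$ is
infinite, $R(x,y)$ fails. \qed

\medskip\noindent
To pass from dependence to powers we use a functional equation. It is the
multiplicative case of the group configuration \cite{EH}; Kim and Roush
\cite{KR} exploit dependence similarly on elliptic curves.

\begin{lemma}\label{group}
Let $x,z\in K$ be algebraically independent over $k$. Let $x',z'\in K^\times$ be
such that $x'$, $z'$ and $x'z'$ are algebraic over $k(x)$, $k(z)$ and $k(xz)$
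respectively. Then there is $\lambda\in k$ with $dx'/x'=\lambda\,dx/x$ and
$dz'/z'=\lambda\,dz/z$.
\end{lemma}

\noindent
Proof: We have $dx'/x'=\lambda\,dx/x$ and $dz'/z'=\mu\,dz/z$, where
$\lambda\in k(x,x')$ and $\mu\in k(z,z')$. The sum of these two forms is a
multiple of $dx/x+dz/z$. Since $dx$ and $dz$ are linearly independent over $K$,
we get $\lambda=\mu$. This element is algebraic over both $k(x)$ and $k(z)$, so
it lies in $k$. \qed

\subsection{The proof of Theorem \ref{finite}b)}
By part a) we may assume that the characteristic is zero. Fix $u\in K$
algebraically independent of $t$. Let $J$ be the definable set of pairs
$(\tau,\upsilon)\in(K\setminus k)\times K^\times$ satisfying
\[
R(t,\tau)\ \wedge\ R(u,\upsilon)\ \wedge\ R(tu,\tau\upsilon).
\]
By Lemmas \ref{dep} and \ref{group} and by \eqref{res}, $J$ consists exactly of
the pairs $(ct^n,c'u^n)$ with $c,c'\in k^\times$ and $n\in\Z\setminus\{0\}$. Fix
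such a pair. We claim that for $x,y\in K^\times$,
\[
y\in k^\times x^n\iff R(x,y)\ \wedge\ R(xt,y\tau)\ \wedge\ R(xu,y\upsilon).
\]
The forward implication is clear. Assume the right-hand side. If $x\in k$, then
$y\in k$ and we are done. Otherwise $x$ is algebraically independent of at least
one of $t$ and $u$. Lemma \ref{group} then gives $dy/y=n\,dx/x$, so
$y/x^n\in k^\times$.

Hence the groups $k^\times K^{\times|n|}$ are uniformly definable, and
Proposition \ref{code} applies. \qed

\subsection{The proof of Theorem \ref{finite}c)}
Again we may assume that the characteristic is zero. Write $K=k(C)$ with $C$ a
smooth projective curve. We first arrange that $C(k)\neq\emptyset$ and that, for
some prime $\ell$, the field $k$ contains the $\ell$th roots of unity and an
element $c\in k^\times\setminus k^{\times\ell}$.

If $k$ is real closed and $K$ is formally real, this holds with $\ell=2$ and
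$c=-1$, by the Artin-Lang theorem. Otherwise, pass to a finite extension over
which $C$ has a point. By Artin-Schreier it is not algebraically closed, so some
prime $\ell$ divides the order of its absolute Galois group. Adjoining the
$\ell$th roots of unity preserves this. A further finite extension then has a
cyclic extension of degree $\ell$, and Kummer theory provides $c$. Note that
$C(k)$ is now infinite.

For $x,y\in K\setminus k$, let $\Gamma(x,y)$ be the definable set of
$(a,b)\in(k^\times)^2$ for which no $\eps\in k^\times$ makes both
$B_1(x,y;a,b;\eps)$ and $B_c(x,y;a,b;\eps)$ split. It has two properties. \\
i) If $y=f(x)$, then $\Gamma(x,y)$ lies in the graph of $f$. \\
ii) If $P\in C(k)$ and $x$, $y$, $dx$, $dy$ are regular and nonzero at $P$, then
$(x(P),y(P))\in\Gamma(x,y)$.

\noindent
The first is Lemma \ref{split}. In the second, $x-x(P)$ and $y-y(P)$ are
uniformizers at $P$. So the residues of $B_1$ and $B_c$ at $P$ differ by the
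factor $c^{\pm1}$ in $k^\times/k^{\times\ell}$, and one of them is nontrivial.

For $x,y,\tau\in K\setminus k$, let $\Pi(x,y;\tau)$ say that
\[
a_1a_4=a_2a_3\ \Longrightarrow\ b_1b_4=b_2b_3
\]
whenever $(a_1,b_1),(a_2,b_2)\in\Gamma(x,y)$ and
$(a_3,b_3),(a_4,b_4)\in\Gamma(t,\tau)$.

\medskip\noindent
Claim: $\Pi(x,y;\tau)$ holds if and only if $y\in k^\times x^n$ and
$\tau\in k^\times t^n$ for some integer $n\neq0$.

\medskip\noindent
Proof: Sufficiency follows from i). Assume $\Pi(x,y;\tau)$, and write
$dy/y=\lambda\,dx/x$ and $d\tau/\tau=\mu\,dt/t$ with $\lambda,\mu\in K$. Let
$U\subset C$ be the open set where $x,y,t,\tau$ and their differentials are
regular and nonzero. The equation
\[
x(P_1)\,t(P_4)=x(P_2)\,t(P_3)
\]
defines a smooth hypersurface in $U^4$. For $P,P'\in U(k)$ it contains the
rational point $(P,P,P',P')$, so rational points are dense in the component
through this point. By ii) and $\Pi$, the identity
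$y(P_1)\tau(P_4)=y(P_2)\tau(P_3)$ holds on that component. The logarithmic
differentials of the two equations at $(P,P,P',P')$ are therefore proportional,
which says that $\lambda(P)=\mu(P')$. As $U(k)$ is infinite,
$\lambda=\mu\in k$. By \eqref{res} this constant is an integer $n$, and $n\neq0$
because $\tau\notin k$. \qed

\medskip\noindent
So the elements $\tau$ with $\Pi(t,\tau;\tau)$ are the constant multiples of the
$t^n$ with $n\neq0$. For such $\tau$ we have
\[
k^\times\cup\{y:\exists x\ \Pi(x,y;\tau)\}=k^\times K^{\times|n|}.
\]
Proposition \ref{code} completes the proof. \qed

\section{From finite sets to isomorphism}

\subsection{Weak second-order logic}
A \textbf{weak second-order} formula may quantify over finite relations of any
arity, as well as over elements. In an infinite field such formulas can speak of
finite sequences, viewed as functions on finite linearly ordered sets, and hence
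of finite recursions. In particular they express each of the following, where
$Z$ is a set which is itself defined by such a formula. \\
$\bullet$ $x$ is an $n$th power for every $n\geq1$. \\
$\bullet$ $x$ lies in the subring, or the subfield, generated by $Z$. (Some
finite sequence ends in $x$, and each of its terms lies in $Z\cup\{0,1\}$ or
arises from earlier terms by one arithmetic operation.) \\
$\bullet$ $x$ is algebraic over a subfield $Z$. (Some sequence
$1=h_0,\ldots,h_n=0$ has $h_{i+1}-xh_i\in Z$ for all $i<n$.)

\noindent
Algebraic independence of a tuple of fixed length is therefore expressible too.

The formula furnished by Theorem \ref{finite} depends on $K$. The next
proposition shows that it keeps its meaning in the fields with which we compare
$K$.

\begin{prop}\label{transfer}
Let $K$ be an infinite field which defines finite sets. There are a first-order
sentence $\alpha$ true in $K$, and a translation $\Theta\mapsto\Theta^*$ of weak
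second-order formulas into first-order formulas, both without parameters, such
that $\Theta$ and $\Theta^*$ are equivalent in $K$ and in every model of
$\alpha$ which has a nontrivial discrete valuation.
\end{prop}

\noindent
Proof: Choose a formula $\varphi(x;y,z)$ such that, for some tuple $z$ in $K$,
the family $\FF_z$ of the sets $\varphi(\,\cdot\,;y,z)$ is the family of finite
subsets. In any field, call $z$ \emph{inductive} if $\FF_z$ contains the empty
set and is closed under adjoining one element. Provided an inductive $z$ exists,
let $\FF$ be the intersection of the $\FF_z$ over all inductive $z$. This family
is uniformly definable without parameters and contains all finite sets. In $K$
it contains nothing else.

In an infinite field, the finite $m$-ary relations are exactly the sets
\[
\{a\in A^m:a_1+\lambda a_2+\cdots+\lambda^{m-1}a_m\in B\}
\]
with $A$ and $B$ finite. This is because the displayed linear form is injective
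on $A^m$ for all but finitely many $\lambda$. Let $\Theta^*$ be obtained by
replacing quantifiers over finite relations by quantifiers over $\lambda$ and
over $A,B\in\FF$. It is equivalent to $\Theta$ in any infinite field in which
$\FF$ is the family of finite sets.

For $\ell=2,3$ the function $E_\ell(Y,z)=z^{\ell^{\#Y}}$, for finite $Y$, has a
weak second-order definition. We use its translation to define $E_\ell$ in other
fields. Let $\alpha$ assert the following. \\
i) An inductive tuple exists. \\
ii) Each $E_\ell$ is a function of $Y\in\FF$ and $z$, with
$E_\ell(\emptyset,z)=z$ and $E_\ell(Y\cup\{a\},z)=E_\ell(Y,z)^\ell$ for
$a\notin Y$. \\
iii) For every $X\in\FF$ and $x\neq0$ there is $y\neq0$ such that, for all
$Y\in\FF$ contained in $X$, the element $y/x$ is a value of $E_2(Y,\cdot)$ and
$y$ is a value of $E_3(Y,\cdot)$.

\noindent
These hold in $K$. For iii), take $y=x^e$ with $e\equiv1\pmod{2^{\#X}}$ and
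$e\equiv0\pmod{3^{\#X}}$.

Now let $L$ be a model of $\alpha$ with a valuation $w$ onto $\Z$, and suppose
that some $X\in\FF$ is infinite. Apply iii) to an $x$ with $w(x)=1$. For every
$m$, the set $X$ has a subset $Y$ with $m$ elements, and
$E_\ell(Y,z)=z^{\ell^m}$ by ii). So $w(y)$ is divisible by $3^m$ and $w(y)-1$ by
$2^m$, for every $m$. This is impossible. Hence $\FF$ is the family of finite
subsets of $L$. \qed

\subsection{The proof of Theorem \ref{single}}
Recall that a finitely generated extension $K$ of a perfect field $k$ has a
presentation
\begin{equation}\label{pres}
K=k(t_1,\ldots,t_d,y),\qquad G(t_1,\ldots,t_d,y)=0,
\end{equation}
with the $t_i$ algebraically independent and $G$ irreducible over $k$.

\medskip\noindent
a) Finite fields are trivial to characterize, and characteristic zero is covered
by Theorem \ref{old-arith}. Let $K$ be infinite of characteristic $p$, and take
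a presentation \eqref{pres} over $\F_p$. Let $\Theta$ say that $p=0$ and that
the field is generated by elements $t_1,\ldots,t_d,y$, with the $t_i$
algebraically independent and $G(t_1,\ldots,t_d,y)=0$. Every model of $\Theta$
is isomorphic to $K$.

By Theorem \ref{finite}a), Proposition \ref{transfer} applies to $K$. Consider
the conjunction of $\alpha$, $\Theta^*$, ``$p=0$'' and ``some element is not a
$p$th power''. It holds in $K$. A finitely generated model is infinite, so it
has a nontrivial discrete valuation. It therefore satisfies $\Theta$.

\medskip\noindent
b) By Theorem \ref{finite}, Proposition \ref{transfer} applies to $K$. In any
function field over $k$, the constants are exactly the elements which are $n$th
powers for all $n$, since any other element has a zero on one of the curves of
\S\ref{curves}. Take a presentation \eqref{pres}, and let $c$ be the tuple of
coefficients of $G=G_c$. There is then a weak second-order formula $\Theta(c)$
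saying that the field has a presentation \eqref{pres} over its constants, with
equation $G_c$. Every function field has a nontrivial discrete valuation, so
$\alpha\wedge\Theta^*(c)$ characterizes $K/k$ up to $k$-isomorphism.

To remove the constants, let $\kappa$ be the prime field. Choose generators for
the ideal of relations of $c$ over $\kappa$, and a subtuple of $c$ which is a
transcendence basis of $\kappa(c)$. Let $\Psi(c')$ say that $c'$ is a tuple of
constants satisfying these relations, whose corresponding subtuple is
algebraically independent over $\kappa$. If $\Psi(c')$ holds, then $c\mapsto c'$
defines an isomorphism $\kappa(c)\to\kappa(c')$, which extends to an
automorphism of $k$. The fields presented by $G_c$ and $G_{c'}$ are then
isomorphic. So the sentence
$\alpha\wedge\exists c'\,(\Psi^*(c')\wedge\Theta^*(c'))$ characterizes $K$. \qed

\medskip\noindent
Since the subring generated by the constants and given elements has a weak
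second-order definition, Proposition \ref{transfer} also yields the definitions
of polynomial rings mentioned in the introduction.

\subsection{The proof of Theorem \ref{main}}
a) By Theorems \ref{single}b) and \ref{old-geom}, the only remaining case is
that of elliptic curves $E_1,E_2$ in characteristic zero, with isogenies
$\phi,\psi:E_1\to E_2$ of coprime degrees $m,n$. Regard both endomorphism rings
as subrings of $k$, through their action on tangent spaces. For
$\gamma\in\End(E_1)$, the endomorphisms $\phi\gamma\hat\phi$ and
$\psi\gamma\hat\psi$ of $E_2$ are $m\gamma$ and $n\gamma$. So
$\gamma\in\End(E_2)$, and by symmetry the two rings are equal.

If they equal $\Z$, the group of homomorphisms $E_1\to E_2$ is cyclic. The
degree of a generator divides both $m$ and $n$, so $E_1\cong E_2$. Otherwise
$j(E_1)$ and $j(E_2)$ are roots of the same class polynomial, which is
irreducible over $\Q$ \cite[\S13]{Cox}. An automorphism of $k$ then carries one
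to the other, and $K_1\cong K_2$.

\medskip\noindent
b), c) By part a) we may assume that $k$ is not algebraically closed. Then $K_1$
defines finite sets, by Theorem \ref{finite}. By Proposition \ref{transfer},
$K_1$ and $K_2$ satisfy the same weak second-order sentences. Choose
$k$-structures on both fields. In each of them $k$ is the set of elements
algebraic over the prime field $\kappa$. Take a presentation \eqref{pres} of
$K_1$.

Let $k'=\kappa(\gamma)$ be a finite subextension of $k$ containing the
coefficients of $G$. Let $\Sigma(k')$ be the finite set of embeddings
$\sigma:k'\to k$ such that $K_2=k(t_1',\ldots,t'_d,y')$ for some algebraically
independent $t'_i$ and some $y'$ with $G^\sigma(t'_1,\ldots,t'_d,y')=0$. An
embedding is given by a root of the minimal polynomial of $\gamma$. So the
nonemptiness of $\Sigma(k')$ is expressed by a weak second-order sentence. This
sentence is true in $K_1$, hence in $K_2$.

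The sets $\Sigma(k')$ thus form an inverse system of nonempty finite sets. An
element of the limit is an embedding $\sigma:k\to k$, which is surjective
because $k$ is algebraic over $\kappa$. Hence $G^\sigma$ is irreducible over $k$
and presents $K_2$, and $\sigma$ extends to an isomorphism $K_1\to K_2$. \qed

\section{Other base fields}\label{last}

\noindent
A counting argument shows that Question 1 cannot have a positive answer for all
$k$.

\begin{prop}
There is a real closed field $k$ with elliptic curves $E,E'$ such that $k(E)$
and $k(E')$ are elementarily equivalent but not isomorphic.
\end{prop}

\noindent
Proof: Let $I$ be a well-ordered set of cardinality greater than $2^{\aleph_0}$.
Order $\Q(x_i:i\in I)$ so that each $x_i$ exceeds every element of
$\Q(x_j:j<i)$, and let $k$ be the real closure. Call two infinitely large
positive elements comparable if each is less than some power of the other. The
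value group of the natural valuation of $k$ has the values of the $x_i$ as a
$\Q$-basis, so every such element is comparable to exactly one $x_i$. The
comparability classes are therefore well ordered. An automorphism of $k$
preserves the ordering, so it fixes each class. In particular it cannot send
$x_i$ to $x_j$ for $j\neq i$.

Let $E_i/k$ be an elliptic curve with $j$-invariant $x_i$. In $k(E_i)$, the
constants are the elements $c$ such that $c$ or $-c$ is an $n$th power for all
$n$. So an isomorphism $k(E_i)\to k(E_j)$ induces an automorphism of $k$, which
must send $x_i$ to $x_j$. The fields $k(E_i)$ are thus pairwise nonisomorphic.
But there are only $2^{\aleph_0}$ complete theories of fields. \qed

\medskip\noindent
Remarks: We close by saying what is not proved here.

\smallskip\noindent
$\bullet$ Over large fields, Theorem \ref{finite} omits exactly the curves over
algebraically closed fields of characteristic zero and the curves without points
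over real closed fields. Extending it to the first class would show that
$\C(t)$ is undecidable, which as far as we know is open. Accordingly, for
elliptic curves with complex multiplication in characteristic zero we obtain an
isomorphism of fields, but not the statement with constants in Theorem
\ref{single}b).

\smallskip\noindent
$\bullet$ We do not treat infinite algebraic extensions of $\Q$ which are not
large. Over these fields \cite[Corollary 8]{Clark} is not a consequence of our
results. In dimension at least two, the only missing ingredient is Lemma
\ref{dep}.

\smallskip\noindent
$\bullet$ Our argument bypasses isogeny, so it says nothing about Amitsur's
conjecture, which would remove the cyclicity hypothesis from
\cite[Theorem 7a)]{Clark}. For the present state of that problem see
\cite{Kollar}.

\end{document}
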